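\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calg}{\mathcal{G}}
\newcommand{\caln}{\mathcal{N}}
\newcommand{\calp}{\mathcal{P}}

\begin{document}

\title{Chaotic directions for symmetric dispersion relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Novikov conjectured that for a generic triply periodic function the
directions of planes which cut some level surface in a chaotic curve
form a set of Hausdorff dimension less than $2$. We prove this for
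almost every even function, and more generally for almost every
function with a prescribed crystallographic symmetry. There is no
restriction on the genus of the level surfaces. On almost every single
level, the completely irrational chaotic directions have dimension
less than $1$.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Plane sections of a triply periodic surface are well understood when
they are closed or follow a straight strip. Much less is known about
how often they do neither. We study this question for the surfaces
that occur in physics, which have symmetries.

Let $f:\R^3\to\R$ be smooth and $\Z^3$-periodic, let
$B\in\R^3\setminus\{0\}$, and consider the curves
\begin{equation}\label{traj}
f(x)=E,\qquad B\cdot x=z.
\end{equation}
If $f$ is the dispersion relation of a metal, they describe the motion
of an electron of energy $E$ in the magnetic field $B$. We call
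$B\cdot x$ the \emph{height} of $x$. A \emph{trajectory} is a
component of the nonsingular part of \eqref{traj}. It is
\emph{chaotic} if $m\cdot x$ is unbounded on it for every
$m\in\Z^3\setminus\R B$. In this case we also call the pair $(B,E)$ and
the direction $[B]\in\R P^2$ chaotic. We say that $B$ is
\emph{completely irrational} if $B\cdot n\ne0$ for all
$n\in\Z^3\setminus\{0\}$.

The problem of describing the trajectories was posed by
Novikov~\cite{N82}. The work of Zorich~\cite{Z84} and
Dynnikov~\cite{D97,D99} shows that for a generic $f$ an open dense set
of directions is not chaotic, while examples of Tsarev and Dynnikov
(see~\cite{D97}) show that chaotic directions exist. Novikov's
conjecture (see~\cite{MN04,DN05,DMN}) says that their Hausdorff
dimension is less than $2$ for a generic function, and less than $1$
for a generic level surface.

For one polyhedral surface of genus $3$, De Leo and
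Dynnikov~\cite{DD09} identified the chaotic set with the fractal now
called the Rauzy gasket, and proved that it has measure zero. Avila,
Hubert and Skripchenko~\cite{AHS16} proved that its dimension is less
than $2$. For smooth functions, the strongest published result known
to us is the one reported in~\cite[Theorem 2.8]{DMN}: the chaotic
directions have measure zero for a generic even function all of whose
level surfaces have genus at most $3$. See also the questions
in~\cite[Section 4]{PR21}.

Evenness is forced by the physics. Time reversal gives $f(-x)=f(x)$,
and $f$ inherits the point symmetries of the crystal as well. Such
functions form a closed subspace of infinite codimension, so a
statement about generic functions without symmetry says nothing about
them.

Let $\calg$ be a crystallographic group, that is, a group of affine
maps of $\R^3$ whose subgroup of translations is $\Z^3$ and has finite
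index. Let $\phi_0$ be a smooth $\calg$-invariant function and let
$\phi_1,\phi_2,\dots$ be a basis of the real $\calg$-invariant
trigonometric polynomials. Set
\begin{equation}\label{random}
f=\phi_0+\sum_{j\ge1}\xi_j\phi_j,
\end{equation}
where the $\xi_j$ are independent random variables with densities,
$|\xi_j|\le r_j$, and $\sum_j r_j\|\phi_j\|_{C^l}<\infty$ for every
$l$. The words \emph{almost every $\calg$-invariant function} refer to
any measure of this form.

\begin{thma}
For every crystallographic group $\calg$ and almost every
$\calg$-invariant function $f$, the set of chaotic directions of $f$
has Hausdorff dimension less than $2$. In particular, this holds for
almost every even function.
\end{thma}

This is our main result. Compared with \cite[Theorem 2.8]{DMN}, it
removes the bound on the genus, allows all symmetry classes, and
replaces measure zero by a bound on the dimension. The same proof
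treats a single level.

\begin{thmb}
For every $\calg$, almost every $\calg$-invariant $f$ and almost every
$E$, the completely irrational directions $[B]$ for which $(B,E)$ is
chaotic form a set of Hausdorff dimension less than $1$.
\end{thmb}

Genericity in both theorems is in the sense of measure. We prove
nothing about an individual function, and we give no lower bound for
the dimension.

The plan is as follows. Section~\ref{s:not} introduces periodic graphs
with an interval of heights at each vertex. Section~\ref{s:trans}
collects the generic properties of $f$ that we need, and in
Section~\ref{s:model} we describe the sections of $\{f\le E\}$ by such
a graph. In Section~\ref{s:ind} we reduce, by induction on the Betti
number, to graphs with \emph{thin} parameters. Section~\ref{s:cycle}
contains the Cycle Lemma. In Section~\ref{s:one} we use it to bound
the dimension of the set of thin parameters. Theorems~A and~B are
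deduced in Sections~\ref{s:two} and~\ref{s:B}.

Several tools are borrowed. The link between chaotic sections and thin
systems of isometries is due to Dynnikov~\cite{D08}, and the balance
equation $L=0$ below goes back to Levitt~\cite{L93} and
Gaboriau, Levitt and Paulin~\cite{GLP94}. The widening of a graph of
leaves is the smoothing of Reeb graphs of~\cite{SMP16}. In
Lemma~\ref{l:nbhd} we differentiate a density of clusters, as is done
in percolation theory~\cite{AKN87}.

The new part is the parameter exclusion. At each scale, the surviving
parameters are divided into convex polytopes, and we exclude a
homothetic copy of each polytope at one of its vertices. Without a
central symmetry, a connected graph with two independent cycles
collapses at every vertex, and exclusion follows at once. With a
central symmetry this fails: the collapsing graph may consist of two
disjoint circles, each held at a fixed height by the symmetry. We then
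widen the intervals by unequal amounts. If no such widening leads to
exclusion, we show that the graph has Betti number $3$. In that
remaining case parameters can survive for many scales near such a
vertex, and we control them by a renewal inequality.

\section{Notation}\label{s:not}

We denote by $G$ either $\Z^3$ or the group of all maps
$x\mapsto n\pm x$, $n\in\Z^3$, and we put $\nu=[G:\Z^3]$. After a shift
of the origin, the elements of $\calg$ with linear part $\pm I$ form
such a group. We write $|\cdot|$ for length or Lebesgue measure, and
$b_1$ for the first Betti number.

A \emph{$G$-graph} is a locally finite graph $\tilde\Gamma$ with an
action of $G$ which is free on the vertices and has finitely many
orbits of vertices. We put $\Gamma=\tilde\Gamma/\Z^3$. If $\nu=2$, the
involution induced on any quotient by $\Z^3$ is denoted by $\sigma$. If
$\nu=1$, then $\sigma$ is the identity. The \emph{rank} of a connected
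$\Gamma$ is the rank of the image of $H_1(\Gamma)\to\Z^3$.

A \emph{parameter} $p$ consists of a vector $B$ and of intervals
$J_v=[a_v,b_v]$, one for each vertex of $\tilde\Gamma$, such that
\[
J_{gv}=B\cdot n\pm J_v\qquad\text{for } g:x\mapsto n\pm x .
\]
The pairs $(v,a_v)$ and $(v,b_v)$ are the lower and upper
\emph{endpoints}. A \emph{tie} is an equality between the heights of
two different upper, or two different lower, endpoints. We write
$p\le q$ if $p$ and $q$ have the same $B$ and $J_v(p)\subset J_v(q)$
for all $v$. The parameter $p+t$ has the intervals $[a_v-t,b_v+t]$,
which may be empty if $t<0$.

\begin{definition}
Let $\tilde\Gamma_z$ be the subgraph spanned by the vertices with
$z\in J_v$. The parameter $p$
\begin{itemize}
\item \emph{percolates} if some $\tilde\Gamma_z$ has an infinite
component;
\item is \emph{acyclic} if all components of all $\tilde\Gamma_z$ are
finite trees;
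\item is \emph{critical} if $a_v<b_v$ for all $v$, $p$ percolates, and
$p-t$ does not for any $t>0$;
\item is \emph{flat} if some $\tilde\Gamma_z$ has an infinite connected
subgraph whose vertices lie in finitely many orbits of a subgroup of
$\Z^3$ of rank at most $2$.
\end{itemize}
\end{definition}

Assume that the intervals are nonempty. For an edge $e=uv$ let $J_e$ be
the convex hull of $J_u\cup J_v$. Let $Y\subset\tilde\Gamma\times\R$ be
the union of the segments $\{\text{midpoint of }e\}\times J_e$ and of
the rectangles $(\text{half-edge at }v)\times J_v$. The components of
the horizontal slices of $Y$ are the \emph{leaves}. The \emph{size}
$\#F$ of a leaf $F$ is the number of midpoints in it.

If $p$ does not percolate, then by compactness the sizes are bounded.
The space of leaves is then a graph $\tilde R(p)$ with a height
function $H$. Its vertices are the leaves that contain an endpoint. We
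direct the edges upwards, measure length by $H$, and put
$R(p)=\tilde R(p)/\Z^3$. The size is constant on each open edge, and
\begin{equation}\label{area}
\int_{R(p)}\#F=\sum_{e\in\Gamma}|J_e| .
\end{equation}
We will use two facts.
\begin{itemize}
\item[(R1)] The projection $Y\to\tilde\Gamma$ has intervals as fibers,
so it is a homotopy equivalence. The map $Y\to\tilde R(p)$ has connected
fibers, so it is onto on fundamental groups, and it is a homotopy
equivalence if $p$ is acyclic. The same holds modulo $\Z^3$. If a leaf
contains a cycle, then $b_1(R(p))<b_1(\Gamma)$, since free groups of
finite rank are Hopfian.
\item[(R2)] For $t\ge0$, the leaves of $p+t$ at height $z$ correspond
to the components of the \emph{slab} $\{|H-z|\le t\}\subset\tilde R(p)$.
Indeed, both correspond to the components of
$Y\cap(\tilde\Gamma\times[z-t,z+t])$.
\end{itemize}

A $G$-graph is \emph{branched} if $\Gamma$ is connected and directed,
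with the directions reversed by $\sigma$ when $\nu=2$, and if every
vertex is a \emph{split} (one incoming edge and at least two outgoing
ones) or a \emph{merge} (the reverse). The upper endpoints of the splits
and the lower endpoints of the merges are called \emph{essential}. We
put $k=b_1(\Gamma)-1$. Let $\calp$ be the cone of parameters with
$a_v\le b_v$ for all $v$ and
\[
a_u\le a_v,\quad b_u\le b_v\qquad\text{for every edge }u\to v,
\]
and let $\calp^\circ$ be given by the strict inequalities. Define a
linear function by
\begin{equation}\label{L}
L(p)=\sum_{e\in\Gamma}|J_e|-\sum_{v\in\Gamma}(\deg v-1)|J_v|,
\qquad p\in\calp .
\end{equation}
It has integer coefficients and does not depend on the inessential
endpoints. Moving the $G$-orbit of the essential endpoint of $v$ outwards
by $s$ lowers $L$ by $\nu(\deg v-2)s$, and $L(p+t)=L(p)-2kt$. In a leaf
which is a finite tree we have $\#F-\sum_{v\in F}(\deg v-1)=1$. Hence
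\begin{equation}\label{LR}
L(p)=|R(p)|\qquad\text{for acyclic }p\in\calp .
\end{equation}

If $p\in\calp^\circ$ does not percolate, then $R(p)$ has no sources or
sinks, because $\Gamma$ has none. If $p\le q$ are acyclic elements of
$\calp^\circ$, the natural map $R(p)\to R(q)$ preserves the lengths of
paths. It is a homotopy equivalence, and therefore it is onto.

\begin{definition}
A parameter $p\in\calp^\circ$ is \emph{thin} if $L(p)=0$ and $p-t$ is
acyclic for all $t>0$.
\end{definition}

\section{Transversality}\label{s:trans}

A \emph{singular point} of $(B,E)$ is a point of $\{f=E\}$ which is
critical for the restriction of $f$ to the plane of constant height
through it. We call $(B,E)$ \emph{tame} if $B$ is completely irrational
and each singular point either is nondegenerate for this restriction, or
has $df\ne0$ and is of type $s_1^3\pm s_2^2$ (a \emph{fold}). A
\emph{saddle} is a nondegenerate singular point of index $1$ with
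$df\ne0$.

\begin{lemma}\label{l:generic}
Almost every $\calg$-invariant $f$ has the following properties.
\begin{itemize}
\item[(i)] It is a Morse function, and critical points in different
$\calg$-orbits have different values.
\item[(ii)] The pairs $([B],E)$ with $B$ completely irrational which are
not tame form a set of Hausdorff dimension at most $1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $B$ be completely irrational. If the linear part $A$ of an element
of $\calg$ preserves the plane $B^\perp$, then $A^TB=\pm B$. So $B$
annihilates $(A\mp I)\Z^3$, and $A=\pm I$. Consequently:
\begin{equation}\label{orbits}
\parbox{0.82\textwidth}{singular points with $df\neq0$ have trivial
stabilizers, and two of them lie in one $\calg$-orbit only if they lie
in one $G$-orbit.}
\end{equation}

By averaging, the $\phi_j$ span all invariant jets of a given order
along any finite set of orbits. So we may use the parametric
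transversality theorem, locally and with finitely many $\xi_j$, and then
Fubini's theorem.

The points with a given stabilizer form an open subset of an affine
subspace, of dimension $d$, say. Among the invariant $2$-jets at these
points the critical ones have codimension $d$. The degenerate critical
ones have larger codimension, since there is an invariant positive
definite quadratic form. Thus almost every $f$ is Morse. Its critical
values on different orbits can be varied independently, which gives (i).

At points with trivial stabilizer and $df\ne0$, the condition that the
restriction of $f$ to the plane $\ker df$ is degenerate and not a fold
has codimension $2$ in the space of $3$-jets. So it holds on a countable
union of curves, and we take their images under
$x\mapsto([df(x)],f(x))$. At a critical point of $f$, the Hessian is
degenerate on $B^\perp$ only if $[B]$ lies on a conic. This gives (ii).
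\end{proof}

\begin{lemma}\label{l:subm}
Let $(B_0,E_0)$ be tame for a function $f_0$ of the form \eqref{random}
which satisfies \textup{(i)}. Let $x_1,\dots,x_l$ represent the
$G$-orbits of saddles, and let $c=(c_1,\dots,c_l)$ be the heights of
their continuations. There is $n$ such that the map
$(B,E,\xi_1,\dots,\xi_n)\mapsto(B,c)$ is a submersion for all $(B,E,f)$
near $(B_0,E_0,f_0)$. If $E_0$ is a critical value, the same holds with
$E$ replaced by the continuation of this critical value.
\end{lemma}

\begin{proof}
Write $df(x_i)=\beta_iB$. Then
$\partial c_i/\partial\xi_j=-\phi_j(x_i)/\beta_i$. By \eqref{orbits}, a
finite combination of the $\phi_j$ can take any prescribed values at
$x_1,\dots,x_l$ and vanish at all critical points of $f_0$.
\end{proof}

\section{The graph of a level surface}\label{s:model}

By a \emph{section} of a set we mean its intersection with a plane of
constant height. We need the following results of Dynnikov.

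\begin{theorem}[{\cite{D97,D99}; see \cite[Lemma 2.1, Theorem 2.4]{DMN}}]
\label{t:dyn}
Let $g$ belong to a certain open dense set of smooth periodic functions,
and let $B$ be completely irrational.
\begin{itemize}
\item[(i)] For each $E$, the bounded components of the sections of
$\{g=E\}$ have uniformly bounded diameters.
\item[(ii)] If there are unbounded components for two values of $E$,
then there is $m\in\Z^3\setminus\{0\}$ such that $m\cdot x$ is bounded on
each of them.
\end{itemize}
\end{theorem}

\begin{lemma}\label{l:barrier}
Let $B$ be completely irrational and let $(B,E)$ be chaotic for $f$.
\begin{itemize}
\item[(i)] No section of $\{f\le E\}$ contains an unbounded closed
connected set on which $m\cdot x$ is bounded for some
$m\in\Z^3\setminus\{0\}$.
\item[(ii)] If $E'<E$, all components of the sections of $\{f\le E'\}$
are bounded.
\end{itemize}
\end{lemma}

\begin{proof}
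(i) Suppose that there is such a set, with $m$ primitive and
$|m\cdot x|\le D$. Use linear coordinates $y_1=m\cdot x$, $y_2$,
$z=B\cdot x$. Call a height good if, for every $M$, the section of
$\{f\le E\}$ at that height contains a continuum in the rectangle
$|y_1|\le D$, $|y_2|\le M$ which joins the sides $y_2=\pm M$.

The lattice $\Lambda=m^\perp\cap\Z^3$ is cocompact in the
$(y_2,z)$-plane. Translating long pieces of our set by $\Lambda$ and
taking Hausdorff limits, we find a good height. The set of good heights
is closed and invariant under the dense group $B\cdot\Lambda$, so all
heights are good. Translating by $\Z^3$, we get such continua in every
strip $|y_1-j|\le D$, $j\in\Z$, of every plane.

A chaotic trajectory contains a compact arc on which $y_1$ varies by more
than $2D+2$. We can push this arc slightly into $\{f>E\}$, and it still
has to meet one of these continua. This is a contradiction.

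(ii) Suppose not, and take $g$ as in Theorem~\ref{t:dyn} so close to $f$
that, for an interval of values $c$,
\[
\{f\le E'\}\subset\{g<c\},\qquad\{f\ge E\}\subset\{g>c\}.
\]
The open sets $\{g<c\}$ and $\{g>c\}$ have sections containing continua
of arbitrarily large diameter. Since $B\cdot\Z^3$ is dense, they contain
such continua in every plane. Two of them in the same plane, one in each
set, are separated by a component of the section of $\{g=c\}$, which
must then have large diameter. By Theorem~\ref{t:dyn}(i) there are
unbounded components for all these $c$. They lie in $\{f\le E\}$, so
Theorem~\ref{t:dyn}(ii) contradicts (i).
\end{proof}

\begin{lemma}\label{l:model}
Let $f_0$ be a $G$-invariant Morse function with $\gamma$ critical points
modulo $\Z^3$. Let $E_0$ be a regular value and let $(B_0,E_0)$ be tame.
There are a $G$-graph and a neighborhood $\caln$ of $(B_0,E_0,f_0)$ such
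that each $(B,E,f)\in\caln$ with $G$-invariant $f$ determines parameters
$p$ with two kinds of endpoints. The \emph{saddle endpoints} are the
heights of the continued saddles; there is one for each saddle, and it
belongs to a vertex of degree $2$. The \emph{free endpoints} can be
chosen, equivariantly, anywhere in small open intervals. If $B$ is
completely irrational and $(B,E)$ is chaotic, then for every such choice
\begin{itemize}
\item[(i)] $p$ is critical and not flat;
\item[(ii)] if $t>0$ is small and $S$ is large, every subgraph of
$R(p-t)$ whose leaves have size at least $S$ has $b_1\le\gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
Near any point we use coordinates $(s_1,s_2,u)$, depending continuously
on $(B,f)$, in which $u$ is the height up to a constant. By the Morse and
splitting lemmas with parameters we may assume that $f-E_0$ equals $s_1$
near a nonsingular point of the level, $\pm s_1^2\pm s_2^2+\varphi(u)$
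near a nondegenerate singular point, and $\pm s_2^2+g(s_1,u)$ with
$\partial_{s_1}^3g>0$ near a fold.

Take a box $|s_1|,|s_2|\le r$, $|u|\le r'$, with $r$ small and
$r'\ll r^3$. From each section of $\{f\le E\}$ in the box discard the
components which do not reach its sides. If $\caln$ is small, one of the
following holds for all data in $\caln$ and all heights in the box, and
also in the doubled box.
\begin{itemize}
\item Nothing remains. This happens at minima and where $f_0>E_0$.
\item A nonempty connected set remains. This happens at nonsingular
points of $\{f_0\le E_0\}$, at maxima and at folds.
\item The center is a saddle, where $f-E_0=s_2^2-s_1^2+\varphi(u)$ with
$\varphi'\ne0$. The halves $s_1\ge0$ and $s_1\le0$ of the section are
nonempty and connected. They meet exactly at the height of the saddle
and on one side of it.
\end{itemize}
In the second case we call what remains of the box a \emph{tile}. In the
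third case each half is a tile.

Cover $\R^3$ by the interiors of finitely many $G$-orbits of boxes,
indexed so that $G$ acts freely. We arrange that each singular point lies
in only one box, and that the boxes of the singular points stay disjoint
when doubled. Each tile is a vertex of our graph. Its interval is the
range of heights of its box, shortened so slightly that the boxes still
cover $\R^3$.

The other vertices have degree $2$. The two halves of a saddle box are
joined through a vertex whose interval runs from the height of the
saddle, on the side where they meet, to slightly beyond the box. For two
tiles of different boxes consider the compact set of heights at which
they meet, for the data $(B_0,E_0,f_0)$. A common point is not singular,
so at these heights the doubled tiles have a common interior point. Cover
this set by the interiors of finitely many intervals on which the doubled
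tiles still have a common interior point, and for each interval join the
two tiles through a new vertex. These properties persist if $\caln$ is
small and the free endpoints move a little.

By construction, tiles in one leaf lie in one component of a section of
$\{f\le E\}$. Conversely, a component which is not contained in a box is
the union of the sections of the tiles that lie in it and are present at
that height, and all these tiles belong to one leaf. So large leaves
correspond bijectively to large components.

A chaotic trajectory is unbounded, so $p$ percolates. If $p-t$
percolated, so would the parameter of some $E'<E$, contrary to
Lemma~\ref{l:barrier}(ii). By Lemma~\ref{l:barrier}(i), $p$ is not flat.

Finally, for small $t$ we can perturb $f$ near the saddles so that $p-t$
is a parameter of $(B,E,f')\in\caln$. By a further perturbation near the
folds we make all singular points nondegenerate. Since $p-t$ does not
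percolate, the components of the sections of $\{f'\le E\}$, modulo
$\Z^3$, form a finite graph. It is a quotient of $\{f'\le E\}/\Z^3$ with
connected fibers, so by the Morse inequalities it has $b_1\le\gamma$. A
subgraph as in (ii) embeds in it.
\end{proof}

Critical levels can be replaced by regular ones.

\begin{lemma}\label{l:critlevel}
Let $f_0$ satisfy Lemma~\ref{l:generic}\textup{(i)}, let $E_0$ be a
critical value, and let $(B_0,E_0)$ be tame. There is a $G$-invariant
function $\chi$, supported near the critical points of this level, with
the following properties. Lemma~\ref{l:model} applies to
$(B_0,E_0,f_0+\chi)$, which has the same saddles as $(B_0,E_0,f_0)$. If
$(B,f)$ is close to $(B_0,f_0)$, $f$ is $\calg$-invariant, $E$ is the
continued critical value, and $(B,E)$ is chaotic for $f$, then it is
chaotic for $f+\chi$.
\end{lemma}

\begin{proof}
In a box around a critical point,
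$f_0-E_0=\pm s_1^2\pm s_2^2+\varphi(u)$, where $\varphi$ has a double
zero and constant sign elsewhere. Let $\chi=\chi_1(s_1,s_2)\chi_2(u)$ be
a small bump of the same sign, with $\chi_1$ constant near the origin.
Then the level $E_0$ of $f_0+\chi$ has no singular points in the box.

For nearby data, each of $f$ and $f+\chi$ has exactly one critical point
in each section of the box. The way in which the level $E$ joins the
boundary points of the section is determined by the sign of the critical
value minus $E$. This sign is the same for both functions, except at the
single height where it vanishes for $f$. No trajectory of $f$ crosses the
box at that height. So every unbounded trajectory of $f$ stays within
bounded distance of a trajectory of $f+\chi$.
\end{proof}

\section{Induction}\label{s:ind}

In this section $p$ is a critical parameter with completely irrational
$B$. Thus each $\Z^3$-orbit contains at most one endpoint of a given
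height.

\begin{lemma}\label{l:sub}
For every $S$ and all small $t>0$, the graph $R(p-t)$ has a
$\sigma$-invariant subgraph $K$ without sources or sinks, such that all
leaves in $K$ have size at least $S$ and some slab $\{|H-z|\le t\}$ of
the lift $\tilde K$ has an unbounded component.
\end{lemma}

\begin{proof}
Take an infinite simple path $v_0,v_1,\dots$ in some $\tilde\Gamma_z$.
Dropping an initial part, we may assume that $z$ is interior to every
$J_{v_i}$. Fix $S'\gg S$. There are finitely many orbits of pairs of
vertices at distance at most $S'+1$. So for small $t$ the intervals
$J_{v_i}(p-t)$ and $J_{v_j}(p-t)$ meet whenever $|i-j|\le S'+1$. They
also meet $[z-t,z+t]$. By Helly's theorem the intervals
\[
I_i=[z-t,z+t]\cap\bigcap_{i\le j\le i+S'}J_{v_j}(p-t)
\]
satisfy $I_i\cap I_{i+1}\ne\emptyset$. The image of
$\bigcup_i\{v_i\}\times I_i$ in $\tilde R(p-t)$ is therefore an unbounded
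connected subset of a slab, and its leaves have size at least $S'$. Let
$K_0$ be the smallest subgraph of $R(p-t)$ containing its projection.

When the height passes a vertex, a leaf loses a bounded number of
vertices and edges of $\tilde\Gamma$. So a vertex of size $s$ has an
outgoing and an incoming edge of size at least $s/C-C$, with $C$
independent of $t$. From each vertex of $K_0$ go upwards, always along an
edge of largest size, until a vertex is repeated, and do the same
downwards. The number of steps is bounded by the number of endpoints in
$\Gamma$. Let $K$ be the union of $K_0$, these paths, and their images
under $\sigma$.
\end{proof}

\begin{proposition}\label{p:reduce}
There are a branched $G_*$-graph $\Gamma_*$, where $G_*=G$ or
$G_*=\Z^3$, and a thin parameter $p_*$ on it, with the same $B$, such
that:
\begin{itemize}
\item[(a)] to each essential endpoint of $p_*$ is assigned an endpoint
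of $p$ of the same height and kind (upper or lower); the assignment is
$G_*$-equivariant and sends different $G_*$-orbits to different
$G$-orbits;
\item[(b)] if $p$ has no ties, a vertex to which an endpoint of $v$ is
assigned has degree at most $\deg v+1$;
\item[(c)] if $p$ is not flat, then $\Gamma_*$ has rank $3$;
\item[(d)] $b_1(\Gamma_*)\le b_1(K)$, where $K$ is as in
Lemma~\ref{l:sub}, with $S$ as large and $t$ as small as we wish.
\end{itemize}
\end{proposition}

\begin{proof}
In Lemma~\ref{l:sub} choose $t$ so that no upper endpoint of $p-t$ has
the height of a lower one. Then each vertex of $R(p-t)$ has only one
incoming edge or only one outgoing edge. Let $K'$ be the component of $K$
over which the unbounded part of the slab lies. It is not a circle, since
$H$ is proper on each line covering a directed circle. Erasing the
vertices of degree $2$ in $K'$, we get a branched graph $\Gamma_1$. Its
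group is $G$ if $\sigma K'=K'$, and $\Z^3$ if
$\sigma K'\cap K'=\emptyset$.

Give a vertex $x$ the interval $[H(x)-t,H(x)+t]$. This defines
$p_1\in\calp^\circ$, whose leaves are the components of the slabs of
$\tilde K'$. By (R2), $p_1$ is critical.

A split $x$ is a leaf of $p-t$ containing an upper endpoint $(v,b_v-t)$,
so its essential endpoint has height $b_v$. Merges are similar. This
gives an assignment as in (a). If there are no ties, the outgoing edges of
$x$ correspond to pieces into which the removal of $v$ cuts the leaf, so
there are at most $\deg v$ of them. If the original graph is branched
and $p\in\calp^\circ$, then inessential endpoints do not disconnect
leaves. In that case we assign only essential endpoints, and if there are
no ties among them, then $\deg x\le\deg v$. Finally, if $p_1$ is flat,
then so is $p$, because the leaves of $p-t$ have bounded size.

If $p_1$ is not thin, we repeat the construction, and we claim that $b_1$
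drops. If $p_1-t$ has a leaf with a cycle for small $t$, this follows
from (R1). Otherwise all $p_1-t$ are acyclic, so $L(p_1)>0$ and
$|R(p_1-t)|\ge L(p_1)$. By \eqref{area} the new subgraph has length
$O(1/S)$. For large $S$ it is thus a proper subgraph of a connected graph
without vertices of degree $1$, and so it has smaller $b_1$.

The process therefore stops at a thin parameter $p_*$, which satisfies
(a), (b) and (d). Since $p_*$ percolates, it is flat if the rank is at
most $2$. This gives (c).
\end{proof}

\section{The Cycle Lemma}\label{s:cycle}

In this section and the next one, $\Gamma$ is a branched graph of rank
$3$ in which every vertex has degree $3$. Thus $k\ge2$, and $\Gamma$ has
$2k$ vertices and $3k$ edges. If $\nu=1$, we identify parameters that
differ by a common shift of all heights. Since the rank is $3$, the sum
$\sum_e|J_e|$ is positive on $\calp\setminus\{0\}$.

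We call $p\in\calp^\circ$ \emph{generic} if it is acyclic and no leaf
contains two endpoints. The vertices of $R(p)$ are then the endpoints. The
$2k$ essential ones have degree $3$, and we call them \emph{branch
points}. The others have degree $2$. The length $\ell_j$ of each edge of
$R(p)$ is a difference of two endpoints, and so extends to a linear
function of the parameter.

\begin{lemma}\label{l:cell}
If $p$ is generic and $\ell_j(q)>0$ for all $j$, then $q$ is generic and
has the same graph of leaves, with the same sizes.
\end{lemma}

\begin{proof}
Give the vertices of $\tilde R(p)$ the heights prescribed by $q$, and
interpolate linearly. The new height increases along each edge. Each
interval $J_v$ or $J_e$ is an ascending edge path between two endpoints.
So we get increasing homeomorphisms $J_v(p)\to J_v(q)$ and
$J_e(p)\to J_e(q)$ which commute with the inclusions $J_v\subset J_e$.
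Hence $q\in\calp^\circ$, and the leaves correspond.
\end{proof}

Thus the generic parameters form a disjoint union of open polyhedral
cones $\{\ell_j>0\text{ for all }j\}$. We call them \emph{cells}.

\begin{lemma}\label{l:ray}
Let $q$ span an extreme ray of the closure of a cell with graph $R$. Let
$Z\subset R$ consist of all vertices and of the edges with
$\ell_j(q)=0$. Then either some component of $Z$ has $b_1\ge2$, or
$\nu=2$ and $Z$ has two $\sigma$-invariant components containing cycles.
\end{lemma}

\begin{proof}
Let $r$ be the rank of the image of $H_1(Z)$ in $\Z^3$. If $\nu=1$, let
$s+1$ be the number of components of $Z$. If $\nu=2$, let $s$ be the
number of pairs of components exchanged by $\sigma$.

For each $B$ vanishing on the cycles of $Z$ there are equivariant heights
with $\ell_j=0$ on $Z$. (For $\nu=2$, average a $\Z^3$-equivariant
solution with its mirror image.) Shifting components gives $s$ further
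independent solutions. Since the solutions form a line, $3-r+s\le1$, that
is, $r\ge s+2$.

Suppose that all components have $b_1\le1$. If $\nu=1$, then $r\le s+1$,
a contradiction. If $\nu=2$, each exchanged pair contributes at most $1$
to $r$, so at least two invariant components contain cycles.
\end{proof}

\begin{lemma}\label{l:lip}
Let $p$ be generic and let $w:R(p)\to[0,\infty)$ be $1$-Lipschitz and
$\sigma$-invariant. Obtain $p^w$ by moving each endpoint outwards by the
value of $w$ at that endpoint. Then $p^w\in\calp$ and
\[
L(p^w)=L(p)-\sum_{x\text{ branch point}}w(x).
\]
If for some $z$ the set $\{|H-z|\le w\}\subset\tilde R(p)$ contains a loop
which is not contractible in $\tilde R(p)$, then $p^w$ is not acyclic.
\end{lemma}

\begin{proof}
The functions $H+w$ and $H-w$ are nondecreasing along every $J_v$ and
$J_e$. This gives $p^w\in\calp$, and the formula follows from \eqref{L}.
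It also shows that if a leaf $F$ of $p$ satisfies $|H(F)-z|\le w(F)$, then
$z\in J_v(p^w)$ and $z\in J_e(p^w)$ for all $v$ and $e$ in $F$. Lift the
loop to $Y$, inserting paths in leaves, and project it to $\tilde\Gamma$.
The resulting loop lies in a leaf of $p^w$, and by (R1) it is not
contractible.
\end{proof}

\begin{lemma}[Cycle Lemma]\label{l:cycle}
There is $\eta=\eta(k)>0$ with the following property. Let $p$ be generic,
let $L(p)=\eps$, and let all inequalities defining $\calp$ hold at $p$
with margin at least $\eps$. Assume one of the following:
\begin{itemize}
\item[(i)] $R(p)$ has a connected subgraph of length at most $\eta\eps$
with $b_1\ge2$;
\item[(ii)] $\nu=2$, $k\ge3$, and $R(p)$ has two disjoint connected
$\sigma$-invariant subgraphs $K_1,K_2$ of length at most $\eta\eps$, each
containing a cycle.
\end{itemize}
Then there is a parameter $q$ which is not acyclic and satisfies
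$p\le q\le p+2\eps$ and $L(q)\ge\eta\eps$.
\end{lemma}

\begin{proof}
By scaling we take $\eps=1$. Suppose that there is no such $q$. All
implied constants will depend only on $k$. In Steps 1 and 2, $p'$ is any
generic parameter with $p\le p'\le p+\frac14$ and $L'=L(p')\ge\frac12$, and
$R'=R(p')$.

\emph{Step 1.} Suppose that paths $P_1,P_2$ lead from a point $y\in R'$ to
cycles of length $O(\eta)$, and that in the universal cover they lead to
two different lines. Let $w\le1$ be as in Lemma~\ref{l:lip}, and suppose
that at each point of $P_i$ the distance to $y$ along $P_i$ is at most
$w+O(\eta)$. We claim that
\begin{equation}\label{cost}
\sum_{x\text{ branch point}}w(x)\ge L'-O(\eta).
\end{equation}
Consider the loops at $y$ which follow $P_i$, go around the cycle and
return. They have different axes, so they do not commute. Their commutator
lifts to a closed noncontractible loop in $\tilde R'$. Each of the two
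loops changes the height by $O(\eta)$, so $|H-z|\le w+O(\eta)$ along the
lift, for a suitable $z$. By Lemma~\ref{l:lip}, the function $w+O(\eta)$
produces a parameter which is not acyclic. By our assumption it has
$L<\eta$, and this is \eqref{cost}.

Taking $w=0$, we see that $R'$ has no connected subgraph of length at most
$2\eta$ with $b_1\ge2$. For $p'=p$ this settles case (i). From now on we
assume (ii).

\emph{Step 2.} Denote the images of $K_1,K_2$ in $R'$ by the same letters.
By Step 1 they are disjoint and each has $b_1=1$. Let $d_i$ be the
distance to $K_i$, and let $\rho(p')=\rho$ be the distance between $K_1$
and $K_2$. We claim that
\begin{align}
&d_1+d_2\le\rho+O(\eta)\quad\text{everywhere in }R',\label{geod}\\
&\min(d_1,d_2)=O(\eta)\quad\text{at every branch point},\label{near}\\
&\rho=L'/k+O(\eta).\label{rho}
\end{align}

Put $\psi_i(r)=\sum_x(r-d_i(x))_+$, summing over the branch points. Let
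$r_i$ be the least value of $d_i$ at a point with two different shortest
paths to $K_i$. For $0<r<r_i$ the ball $\{d_i\le r\}$ retracts to $K_i$,
so it has Euler characteristic $0$. For all but finitely many such $r$ it
therefore has as many ends as branch points. Integrating in $r$, we get
\[
|\{d_i<r\}|=|K_i|+\psi_i(r),\qquad 0<r\le r_i .
\]
Two different shortest paths from a point to $K_i$ lead to different lifts
of $K_i$. So \eqref{cost} applies to $w=(r_i-d_i)_+$, and shows that
$\{d_i\ge r_i\}$ has length $O(\eta)$. Hence $\rho\le r_i+O(\eta)$, and
\begin{equation}\label{ball}
\psi_i(r)=|\{d_i<r\}|+O(\eta),\qquad 0\le r\le\rho .
\end{equation}

For $0\le r\le\rho$ put $\psi(r)=\psi_1(r)+\psi_2(\rho-r)$. The balls
$\{d_1<r\}$ and $\{d_2<\rho-r\}$ are disjoint, so \eqref{ball} gives
$\psi(r)\le L'+O(\eta)$. The opposite inequality is \eqref{cost} for
$w=(r-d_1)_++(\rho-r-d_2)_+$, with $y$ on a shortest path from $K_1$ to
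$K_2$. Thus
\begin{equation}\label{const}
\psi(r)=L'+O(\eta),\qquad 0\le r\le\rho,
\end{equation}
and the two balls cover $R'$ except for a set of length $O(\eta)$.

If $d_1(y)+d_2(y)=\rho+2\delta$, take $r\in[0,\rho]$ within $O(\eta)$ of
$d_1(y)-\delta$. This is possible since $|d_1-d_2|\le\rho+O(\eta)$. The
ball of radius $\delta-O(\eta)$ around $y$ misses both balls, so
$\delta=O(\eta)$. This proves \eqref{geod}.

The function $\psi$ is a sum of convex functions. A branch point with
$d_1\le\rho$ contributes at least $\min(d_1,\rho-d_1)$ to
$\psi(0)+\psi(\rho)-2\psi(\rho/2)$, which is $O(\eta)$ by \eqref{const}.
So at each branch point $d_1=O(\eta)$ or $d_1\ge\rho-O(\eta)$. With
\eqref{geod} this gives \eqref{near}. As there are $2k$ branch points, it
follows that $\psi(\rho/2)=k\rho+O(\eta)$, which gives \eqref{rho}.

\emph{Step 3.} We work first in $R(p)$, where $\rho(p)=1/k+O(\eta)$. Put
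$s=1/(4k)$. Take a branch point on the cycle of $K_1$. Replacing it by its
image under $\sigma$ if necessary, we may assume that it is the upper
endpoint of a split $v$. The intervals of the two outgoing edges of $v$
give two ascending paths of length $s$, which leave this branch point
along different edges.

The ball $\{d_1\le s\}$ is a circle with trees attached. The two paths
cannot both go all the way around the circle, since they would traverse it
in opposite directions while ascending. So one of them enters a tree
within time $\eta$, and ends at a point $y$ with
$s-O(\eta)\le d_1(y)\le s$. By \eqref{geod}, $d_2(y)\le1/k-s+O(\eta)$.

Now move the $G$-orbit of $(v,b_v)$ outwards by $s$. Then move all
endpoints outwards by less than $\eta$, so that endpoints in different
$\Z^3$-orbits have different heights. The new parameter $p'$ lies in
$\calp^\circ$ and has $L(p')=1-2s+O(\eta)$. By our assumption it is
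acyclic. A finite leaf cannot contain two translates of one endpoint, so
$p'$ is generic.

The image of $y$ in $R(p')$ is within $O(\eta)$ of the branch point given
by $v$, and the map $R(p)\to R(p')$ does not increase distances. By
\eqref{near}, this image is within $O(\eta)$ of $K_1$ or of $K_2$. Hence
\[
\rho(p')\le\max\Bigl(s,\frac1k-s\Bigr)+O(\eta)=\frac1k-s+O(\eta).
\]
On the other hand, $\rho(p')=(1-2s)/k+O(\eta)$ by \eqref{rho}. Thus
$s(1-2/k)=O(\eta)$. Since $k\ge3$, this is false for small $\eta$.
\end{proof}

\section{Part I of the proof of Theorem A --- the parameter
exclusion}\label{s:one}

Let $\bar p$ consist of $B$ and of the essential endpoints of $p$, one
from each $G$-orbit. The aim of this section is the following estimate.

\begin{proposition}\label{p:thin}
There is $\alpha=\alpha(k)\in(0,1)$ such that the set
$\{\bar p: p\text{ is thin}\}$ is contained in a countable union of
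compact sets of Hausdorff codimension at least $1+\alpha$.
\end{proposition}

We may assume that the hyperplane $\{L=0\}$ meets $\calp^\circ$. Constants
$C$ will depend only on $k$, while constants $C'$ may depend on
$\tilde\Gamma$. The linear function $N=\sum_e|J_e|+3L$ satisfies
$N(p+t)=N(p)$. Put $p_\eps=p-\eps/(2k)$ and
\begin{gather*}
\Omega=\{p\in\calp: L(p)=0,\ N(p)\le1\},\\
A(\eps)=\{p\in\Omega: p_\eps\text{ is acyclic}\},\qquad
\mu(\eps)=|A(\eps)| .
\end{gather*}
The set $\Omega$ is a compact polytope, and $A(\eps)$ decreases as
$\eps\searrow0$. A \emph{piece of level $\eps$} is a nonempty intersection
of a cell with $\{L=\eps,\ N\le1\}$. The translation $p\mapsto p_\eps$ maps
a subset of $A(\eps)$ onto the union of these pieces. The rest of
$A(\eps)$ consists of a null set and of parameters with
$p_\eps\notin\calp^\circ$, so it has measure at most $C'\eps$.

\begin{lemma}\label{l:excl}
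Let $U$ be a measurable subset of the union of the pieces of level $\eps$,
all of whose elements satisfy \textup{(i)} or \textup{(ii)} of the Cycle
Lemma. Then
\[
|U|\le C\bigl(\mu(C\eps)-\mu(\eps/C)\bigr)+C'\eps .
\]
\end{lemma}

\begin{proof}
At a cost of $C'\eps$ we discard the parameters within a large multiple
of $\eps$ of the boundary of $\calp\cap\{N\le1\}$. For each remaining $p$
take $q$ from the Cycle Lemma, and round the displacements of the endpoints
up to multiples of $\eta\eps/(4k)$. The result is not acyclic and has
$L\ge\eta\eps/2$. Widen it uniformly to a parameter $p^*$ with $L(p^*)=0$.
Then $p^*\in\Omega$, $p^*_{\eta\eps/2}\ge q$ and $p^*_{C\eps}\le p$. So
$p^*\in A(C\eps)\setminus A(\eta\eps/2)$. The vector $p^*-p$ takes at most
$C$ values, and the lemma follows.
\end{proof}

\begin{lemma}\label{l:decay}
There is $\theta=\theta(k)\in(0,1)$ such that
$\mu(\eps)\le C'\eps^\theta$.
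\end{lemma}

\begin{proof}
Put $\eps_n=(4/5)^n$, $\mu_n=\mu(\eps_n)$ and $\lambda=(4/5)^{1/4}$. We
will call some pieces \emph{wide}, and denote by $u_n$ the total measure of
the wide pieces of level $\eps_n$. We will prove that, for some
$n_0=n_0(k)$,
\begin{align}
u_n&\le C(\mu_{n-n_0}-\mu_{n+n_0})+C'\lambda^n,\label{ren1}\\
\mu_n&\le C\sum_{i=0}^n\lambda^{n-i}u_i+C'\lambda^n .\label{ren2}
\end{align}
These inequalities imply the lemma. Indeed, put
$M_n=\sum_{i\le n}\lambda^{n-i}u_i+C'\lambda^n$ and
$T_n=\sum_{j\ge n}M_j$. Summing \eqref{ren1} and using \eqref{ren2}, we
get $\sum_{j\ge n}u_j\le CM_n$ for $n\ge n_0$. Therefore
$T_n\le CM_n=C(T_n-T_{n+1})$. So $T_n$ decays exponentially, at a rate
depending only on $k$, and $\mu_n\le CT_n$.

\emph{Case 1: $\nu=1$ or $k\ge3$.} We call all pieces wide, so that
\eqref{ren2} is clear. Let $Q$ be a piece of level $\eps$. The closure of
its cell meets $\{L=\eps\}$ in a compact polytope, because
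$L=\sum_j\ell_j$ there. Let $q$ be a vertex of this polytope at which $N$
is smallest. Then $(1-\eta)q+\eta Q\subset Q$. On this set the graph $Z$ of
Lemma~\ref{l:ray} has length at most $\eta\eps$, so (i) or (ii) of the
Cycle Lemma holds. The set has measure at least $|Q|/C$, and
Lemma~\ref{l:excl} gives \eqref{ren1}.

\emph{Case 2: $\nu=k=2$.} Let $R$ be the graph of a cell. Now
$H_1(R)\to\Z^3$ is injective, so $\sigma$ acts on $H_1(R)$ as $-1$. Hence
$R/\sigma$ is a tree with two vertices of degree $3$. It follows that $R$
consists of two disjoint circles, each reflected by $\sigma$, and of two
\emph{bridges} between them, exchanged by $\sigma$. It also follows that
the edge lengths, subject only to $\sigma$-invariance, are linear
coordinates on the parameter space. By \eqref{area} and \eqref{LR}, on the
cell we have $N=\sum_j(s_j+3)\ell_j$, where $s_j$ is the size on the
$j$-th edge.

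Let $\kappa$ be the total length of the two circles. The \emph{period} of a
circle is $|B\cdot m|$, where $m\ne0$ is its class in $\Z^3$. A piece $Q$
of level $\eps$ is wide if $\kappa>\eps/2$ somewhere in $Q$, and
\emph{narrow} otherwise.

Let $Q$ be wide, and choose a $\sigma$-orbit of edges of least size $s$ in
the two circles. Then $(s+3)\eps/2\le1$. The parameter $q$ which puts the
whole length $\eps$ on this orbit has $N(q)\le2$, and its graph $Z$ has a
component with $b_1=2$. So $\frac12((1-\eta)q+\eta Q)$ lies in the piece of
level $\eps/2$ of the same cell and satisfies (i). Again
Lemma~\ref{l:excl} gives \eqref{ren1}.

For \eqref{ren2} we need three observations.

(a) \emph{In a wide piece $Q$ of level $\eps$, both periods are at most
$\delta\eps$ on a set of measure at most $C\delta|Q|$.} Take a point of $Q$
with $\kappa>\eps/2$ and move all of $\kappa$ to the orbit chosen above.
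This does not increase $N$, so we stay in the closure of $Q$. The edges of
the orbit have the same direction along their circle, so its period now
exceeds $\eps/2$. It remains to recall that a linear function on a convex
body is at most $\delta$ times its maximal modulus on a set of relative
measure at most $C\delta$.

(b) \emph{If $p_{\eps_i}$ is generic and $p_{\eps_{i+1}}$ lies in a narrow
piece, then their circles have the same classes, up to sign.} Consider the
surjection $R(p_{\eps_i})\to R(p_{\eps_{i+1}})$. The total lengths differ
by $\eps_{i+1}/4$, which is less than the length of the bridges of the
target. So some point $y$ of a bridge has a single preimage $y'$, and we
may assume that neither is a vertex. The components of the complement of
$\{y,\sigma y\}$ have $b_1=1$. The map is an isomorphism on homology, so
the components of the complement of $\{y',\sigma y'\}$ have $b_1\le1$. This
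forces $y'$ to lie on a bridge. Each circle is thus mapped into the
complement of $\{y,\sigma y\}$, and since its homology class is primitive,
(b) follows.

(c) \emph{In a narrow piece of level $\eps$, the classes of the circles
have norm at most $C'/\eps$.} By \eqref{area}, some leaf $y$ in a bridge
has size at most $2/\eps$. Cutting $Y/\Z^3$ along $y$ and $\sigma y$ gives
two parts, each made of $O(1/\eps)$ rectangles and segments. The homology
of each part is generated by one of the circles, and each part contains a
homologically nontrivial loop which crosses every rectangle at most once.

Now let $p\in A(\eps_n)$, and let $i\le n$ be the largest index for which
$p_{\eps_i}$ does not lie in a narrow piece. It exists, since there are no
pieces of level $\eps_0=1$. If $p_{\eps_i}$ lies in a wide piece, then by
(b) its periods are at most $\eps_n$. By (a), such $p$ have measure at most
$C(\eps_n/\eps_i)u_i$.

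Otherwise, outside a null set, $p_{\eps_i}\notin\calp^\circ$. Such $p$ have
measure at most $C'\eps_i$. If $i<n$, then (b) and (c) also give
$|B\cdot m|\le\eps_n$ for some $m\ne0$ of norm at most $C'/\eps_i$. So
their measure is at most $C'\min(\eps_i,\eps_n\eps_i^{-3})$. The sum of
these bounds over $i$ is at most $C'\eps_n^{1/4}$, and \eqref{ren2}
follows.
\end{proof}

Next we show that $A(\eps)$ contains almost all of a neighborhood of
polynomial size of the thin parameters. Constants may now depend on a
compact set $X\subset\calp^\circ$.

\begin{lemma}\label{l:nbhd}
There is $c>0$ such that the following holds for small $t>0$. Let $p\in X$
be thin and let $\|q-p\|\le ct^5$. If $q$ has no ties, then $q-t$ is
acyclic.
\end{lemma}

\begin{proof}
For a large integer $S$ put $h(F)=(1-\#F/S)_+$. Let $\Phi$ be the integral
of $h$ over the leaves modulo $\Z^3$, that is,
\[
\Phi=\sum_{e\in\Gamma}\int_{J_e}
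\Bigl(\frac1{\#F(e,z)}-\frac1S\Bigr)_+dz,
\]
where $F(e,z)$ is the leaf through the midpoint of a fixed lift of $e$. The
integrand is determined by the position of $z$ relative to $O(S^3)$
endpoints, each of which is an $O(S)$-Lipschitz function of the parameter.
So $\Phi$ is $O(S^4)$-Lipschitz. By \eqref{area} and \eqref{LR},
$\Phi(p-\tau)=2k\tau+O(1/S)$ for $0<\tau\le t$, and by continuity also for
$\tau=0$. Hence
\begin{equation}\label{up}
\Phi(q)-\Phi(q-t)\le-2kt+O(1/S)+O(S^4ct^5).
\end{equation}

The function $\tau\mapsto\Phi(q+\tau)$ is piecewise linear on $[-t,0]$. For
all but countably many $\tau$, the endpoints of $q+\tau$ have distinct
heights. The derivative is then the sum, over the endpoints in $\Gamma$, of
$h(F)-\sum_ih(F_i)$. Here $F$ is the leaf through the endpoint, and the
$F_i$ are the pieces which remain when we remove the vertex and the (at
most two) midpoints whose intervals end there. There is one piece for an
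inessential endpoint, and there are at most two for an essential one. As
$1-h$ is subadditive in the size, the term is at least $-2/S$ in the first
case and at least $-1-2/S$ in the second. If the two sides of an essential
endpoint lie in the same piece, or are both infinite, the term is at least
$-2/S$.

Suppose that $q-t$ is not acyclic. Then neither is $q+\tau$, so by
compactness some $\tilde\Gamma_z$ contains a cycle or a bi-infinite simple
path. After translating and passing to a limit, we may assume that $b$
attains its minimum along this path at a vertex $v$. The path then lies in
$\tilde\Gamma_{b_v}$, and both of its edges at $v$ are outgoing. So $v$ is
a split for which the better bound holds. Integrating, we get
\[
\Phi(q)-\Phi(q-t)\ge\bigl(-2k+1-O(1/S)\bigr)t .
\]
This contradicts \eqref{up} if $S$ is about a large constant times $1/t$
and $c$ is small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:thin}]
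Ties are preserved by $p\mapsto p+t$ while $L$ is not, so almost every point
of $\{L=0\}$ has no ties. Let $X\subset\calp^\circ$ be compact. By scaling
we may assume that $N\le\frac12$ on $X$. By Lemmas~\ref{l:nbhd}
and~\ref{l:decay}, the $ct^5$-neighborhood in $\{L=0\}$ of the set of thin
parameters in $X$ has measure at most $\mu(2kt)\le C't^\theta$. So this set
has upper box dimension at most $\dim\calp-1-\theta/5$.

It remains to check that within $\calp^\circ$ thinness depends only on
$\bar p$. This is clear for the condition $L=0$. Consider a cycle or a
bi-infinite simple path in $\tilde\Gamma_z$. From any merge on it we can
descend along the path until we reach a split. So the inequalities
$z\le b_v$ at its merges follow from those at its splits, and symmetrically
for lower endpoints. Thus acyclicity depends only on $\bar p$ as well.

Therefore $\{\bar p:p\text{ thin}\}$ is a countable union of sets whose
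product with a box of inessential endpoints consists of thin parameters in
some compact $X$. The closures of these sets have codimension at least
$1+\theta/5$.
\end{proof}

\section{Part II of the proof of Theorem A --- the chaotic
directions}\label{s:two}

Let $\mathcal Z(f)\subset\R P^2\times\R$ be the set of chaotic pairs
$([B],E)$ with completely irrational $B$.

\begin{proposition}\label{p:pairs}
For almost every $\calg$-invariant $f$, the set $\mathcal Z(f)$ has
Hausdorff dimension at most $2-\alpha$, where $\alpha\in(0,1)$ depends only
on the number of critical points of $f$ modulo $\Z^3$.
\end{proposition}

\begin{proof}
By Lemma~\ref{l:generic} it suffices to consider tame pairs, and functions
which satisfy part (i) of that lemma. Fix the number $\gamma$ of critical
points, and let $\alpha=\min_{2\le k\le\gamma}\alpha(k)$. The space of
triples $(B,E,f)$ is separable and metrizable. So the tame triples with
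regular $E$ are covered by countably many neighborhoods to which
Lemmas~\ref{l:subm} and~\ref{l:model} apply. Similarly, those with critical
$E$ are covered by countably many neighborhoods to which
Lemmas~\ref{l:subm} and~\ref{l:critlevel} apply.

Take a neighborhood of the first kind and a chaotic triple in it, with $B$
completely irrational and saddle heights $c$. Choose the free endpoints, one
from each $G$-orbit, linearly independent over $\Q$ modulo the span of the
coordinates of $B$ and $c$. By Lemma~\ref{l:model} and
Proposition~\ref{p:reduce} we get a thin parameter $p_*$ on a branched graph
$\Gamma_*$ of rank $3$ with $b_1(\Gamma_*)\le\gamma$.

The equation $L(p_*)=0$ is an integer relation between $B$ and the endpoints
of $p$. Every orbit used in Proposition~\ref{p:reduce}(a) occurs in it with
a nonzero coefficient. So all these orbits consist of saddle endpoints, and
$\bar p_*$ is the image of $(B,c)$ under a surjective linear map with
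integer coefficients.

If $p$ has a tie, it is between saddle endpoints. It gives a second integer
relation for $(B,c)$. This relation is independent of $L(p_*)=0$, because it
is preserved by $p\mapsto p+t$. If $p$ has no ties, then all vertices of
$\Gamma_*$ have degree $3$ by Proposition~\ref{p:reduce}(b), and
Proposition~\ref{p:thin} applies. There are countably many graphs and linear
maps. In both cases, therefore, $(B,c)$ belongs to a fixed countable union
$W$ of compact sets of codimension at least $1+\alpha$.

Fix $\xi_j$ for $j>n$, with $n$ as in Lemma~\ref{l:subm}. The preimage of
$W$ in the space of $(B,E,\xi_1,\dots,\xi_n)$ has dimension at most
$n+3-\alpha$. We use the slicing inequality \cite[Theorem 7.7]{M95}: if a
subset of $\R^d\times\R^n$ has Hausdorff dimension at most $n+s$, where
$s\ge0$, then almost all of its fibers over $\R^n$ have dimension at most
$s$. So for almost all $\xi_1,\dots,\xi_n$, the pairs $(B,E)$ with
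$(B,c)\in W$ form a set of dimension at most $3-\alpha$. Since $W$ is a
countable union of compact sets, this is a Borel condition on $f$, and by
Fubini's theorem it holds for almost every $f$.

For a neighborhood of the second kind we apply the same argument to
$f+\chi$. Now $E$ is a function of $f$, and we use only that $(B,c)$ lies in
countably many hyperplanes. We get a set of pairs $(B,E)$ of dimension at
most $2$.

Finally, chaoticity is unchanged when $B$ is multiplied by a scalar. So
passing from $B$ to $[B]$ lowers the dimension by $1$.
\end{proof}

\begin{proof}[Proof of Theorem A]
The completely irrational chaotic directions form the projection of
$\mathcal Z(f)$ to $\R P^2$. The other directions lie on countably many
projective lines. By Proposition~\ref{p:pairs}, the set of chaotic
directions has dimension at most $2-\alpha$.
\end{proof}

\section{Proof of Theorem B}\label{s:B}

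\begin{proof}[Proof of Theorem B]
Let $f$ satisfy the conclusion of Proposition~\ref{p:pairs}. Apply the
slicing inequality, in affine charts of $\R P^2$, to the projection of
$\mathcal Z(f)$ to the $E$-axis. For almost every $E$ the fiber has
Hausdorff dimension at most $1-\alpha$.
\end{proof}

\end{document}
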